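\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\fp}{\operatorname{fp}\!}
\newcommand{\rank}{\operatorname{rk}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[Locality and the continuum limit]{Locality and the continuum limit: Symanzik's expansion to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use multivariate regularisation to expand lattice Feynman amplitudes in the lattice spacing $a$, and to identify the expansion with the amplitudes of a local continuum theory. This proves Symanzik's conjecture to all orders in $a$ and in the coupling, for translation-invariant lattice models with massive or massless fields, in infinite volume or in a periodic or twisted box. Gauge-fixed lattice gauge theories with Wilson or staggered fermions are included, although gauge invariance of the effective vertices is not addressed. We first collect algebraic facts on meromorphic germs with linear poles and on flows in graphs. We then give each line its own complex regulator and flatten the amplitude into integrals over ladders, whose expansions are products of hard and soft factors. These factors depend on disjoint sets of variables, so multivariate minimal subtraction renormalises them separately. As a result, an amplitude with $L$ loops expands in integer powers of $a$ and at most $L$ powers of $\log a$, and the effective vertices are given by an explicit formula which does not involve the volume.
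\end{abstract}

\subjclass[2020]{81T25, 81T15, 81T18, 41A60, 32A20}
\keywords{locality, lattice perturbation theory, Symanzik effective action, symbols, linear poles}

\maketitle
\tableofcontents

\section*{Introduction}

A lattice of spacing $a$ removes the ultraviolet divergences of a Euclidean field theory and leaves the problem of describing the limit $a\to0$. The continuum extrapolations of lattice field theory rest on a description proposed by Symanzik \cite{Sy} and surveyed in \cite{We}. In perturbation theory it consists of two assertions, which we call Symanzik's conjecture.
\begin{itemize}
\item[(S1)] A lattice amplitude with $L$ loops has an asymptotic expansion
\[
\sum_{j\ge j_0}\ \sum_{\nu=0}^{L}c_{j\nu}\,a^j(\log a)^\nu,\qquad j\in\Z .
\]
\item[(S2)] Summed over graphs, these expansions form the renormalised perturbation series of a continuum theory with a local action. The coefficients of this action are Laurent series in $a$ over $\C[\log a]$ and do not depend on the volume.
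\end{itemize}
One-loop sums were analysed by L\"uscher and Weisz \cite{LW}. For any number of loops, the power counting theorem of Reisz \cite{R1} controls the limit of subtracted integrals. It led to the perturbative renormalisability of lattice gauge theory \cite{R2}, and Giedt \cite{Gi} extended the power counting to staggered fermions. These results concern the continuum limit and not the corrections to it. Improved actions were constructed for particular models by renormalisation group methods, by Wieczerkowski \cite{Wi} and by Keller \cite{Ke}, who treated $\Phi^4_4$ and QED$_4$ to all orders. For general lattice actions the expansion serves as a working hypothesis, as in \cite{BWW,HMS}, and we know of no earlier proof. Here we prove (S1) and (S2).

The mechanism can be seen on the Green function of the discrete torus $(\Z/N\Z)^2$ at coinciding points. Put $a=1/N$ and $f(q)=(4\sin^2\pi q_1+4\sin^2\pi q_2)^{-1}$. Let $\varrho$ be a function on $\R^2/\Z^2$ which equals $|q|$ near the origin and is smooth and positive elsewhere. For small $z\neq0$ we have
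\begin{equation}\label{eq:tadpole}
a^{2-z}\!\!\sum_{0\ne k\in(\Z/N\Z)^2}\!\!(f\varrho^z)(ak)
=a^{-z}\!\int_{\R^2/\Z^2}\! f\varrho^z\,dq+\frac1{4\pi^2}\sum_{0\ne k\in\Z^2}|k|^{z-2}+O(a^2),
\end{equation}
both terms on the right being defined by analytic continuation. The first, or \emph{hard}, term knows the lattice but not the volume. The second, or \emph{soft}, term is a continuum amplitude. Their poles at $z=0$ cancel and leave $\frac1{2\pi}\log N$.

With several loops, each term is a product of hard and soft factors, all of which may be singular at $z=0$. The finite part in one variable does not respect such products. We take the remedy from the work of Clavier, Guo, Paycha and Zhang on branched zeta values \cite{CGPZ}. They give each vertex of a tree its own complex variable and flatten the corresponding nested sum of symbols into sums over ladders. This produces a meromorphic germ with linear poles, which they evaluate by a map that is multiplicative on germs in independent variables. We give a variable to each line of an arbitrary graph. Hard and soft factors then depend on disjoint sets of variables, so the same map renormalises each of them separately and no forest formula is needed.

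Several other ingredients are classical. One regulator per line goes back to Speer \cite{Sp} and is combined with the above evaluation in \cite{DZ}. Our ladders are Hepp sectors \cite{He}. The splitting into hard and soft parts is that of the large mass expansion \cite{Sm} and of the expansion by regions \cite{BS}. Becher and Melnikov \cite{BM} proposed it as a method for computing lattice integrals and applied it at one loop.

Part 1 contains the algebra: the evaluation map, and the regions and ladders of a graph. Part 2 contains the analysis. There we
\begin{itemize}
\item expand integrals over ladders (Proposition \ref{prop:ladder});
\item flatten a lattice amplitude into such integrals (Proposition \ref{prop:flat});
\item reassemble the result into hard and soft factors (Theorem \ref{thm:regions}).
\end{itemize}
In Part 3 we apply the evaluation map and obtain (S1) in Theorem \ref{thm:S1} and (S2) in Theorem \ref{thm:S2}. It follows that lattice artefacts can be removed to any order by local counterterms (Corollary \ref{coro:improve}).

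All our statements hold order by order in the coupling and concern models without boundary. For gauge theories they apply after gauge fixing. The effective action is then local, but we do not prove that it can be written in terms of gauge-invariant operators. This refinement and the extension to boundaries are the natural next questions.

\part{Algebraic aspects}

We describe the map which will remove the regulators, and the combinatorial data which will index the expansions.

\section{Locality and multivariate minimal subtraction}

\subsection{Germs with linear poles}
For a finite set $E$, let $\calm(\C^E)$ be the algebra of germs at zero of the form $h/(\lambda_1\cdots\lambda_n)$, with $h$ holomorphic and the $\lambda_i$ non-zero real linear forms. We use the standard inner product, and write $z_S=\sum_{e\in S}z_e$ for $S\subset E$. A \textbf{polar germ} is a germ $h/(\lambda_1^{n_1}\cdots\lambda_p^{n_p})$ with $p\geq 1$ and all $n_i\ge1$, where the $\lambda_i$ are linearly independent and $h$ is a holomorphic function of linear forms orthogonal to them.

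\begin{thm}[\cite{GPZ,CGPZ1}]\label{thm:pi}
The space $\calm(\C^E)$ is the direct sum of the holomorphic germs and the span of the polar germs. The projection $\pi_+$ onto the first summand is compatible with adjoining variables. If $f$ and $g$ depend on mutually orthogonal spaces of linear forms, then $\pi_+(fg)=\pi_+(f)\pi_+(g)$.
\end{thm}

As in \cite{CGPZ}, we set $\calr(f):=(\pi_+f)(0)$. This linear form is invariant under renaming the variables and evaluates holomorphic germs at zero. It has the \textbf{locality} property
\begin{equation}\label{eq:loc}
\calr(fg)=\calr(f)\,\calr(g)\quad\text{if $f$ and $g$ depend on disjoint sets of variables.}
\end{equation}

\begin{lem}\label{lem:degree}
The number $\calr(h/(\lambda_1\cdots\lambda_n))$ depends only on the terms of degree $n$ in the Taylor series of $h$.
\end{lem}
\begin{proof}
Suppose that these terms vanish. We show by induction on $n$ that the number is zero, the case $n=0$ being clear. Take as coordinates a maximal independent subfamily $\lambda_1,\dots,\lambda_p$, together with forms orthogonal to it. Write $h=h_0+\sum_{i\le p}\lambda_ih_i$, where $h_0$ depends only on the latter coordinates and the $h_i$ have no terms of degree $n-1$. By partial fractions, $h_0/(\lambda_1\cdots\lambda_n)$ is a sum of polar germs. The induction hypothesis applies to the other terms.
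\end{proof}

\subsection{Expansions of germs}
\begin{defn}\label{defn:sim}
Let $A(a,\cdot)$ and $A_j(a,\cdot)$, $j\ge j_0$, be germs depending on a small parameter $a>0$. We write $A\sim\sum_jA_j$ if the following holds for each $M$. There are a product $\Pi$ of linear forms and a neighbourhood of zero on which $\Pi\cdot(A-\sum_{j\le M}A_j)$ is holomorphic and uniformly $O(a^M)$.
\end{defn}

Lemma \ref{lem:degree} and Cauchy's inequalities give the following.

\begin{coro}\label{coro:termwise}
\begin{enumerate}
\item If $A\sim\sum_jA_j$, then $\calr(A)=\sum_{j\le M}\calr(A_j)+O(a^M)$ for every $M$.
\item For $h$ holomorphic, $\calr(a^{-z_S}h/(\lambda_1\cdots\lambda_n))$ is a polynomial of degree at most $n$ in $\log a$.
\end{enumerate}
\end{coro}

\section{From graphs to ladders}

\subsection{Flows and regions}
Let $\Gamma$ be a finite connected graph with a set $E$ of oriented internal lines and a set $X$ of external legs. Multiple lines and self-loops are allowed. Let $K_\Gamma$ be the group of \textbf{flows}, that is, of maps $k:E\sqcup X\to\Z$ which are conserved at each vertex. Each $e\in E\sqcup X$ defines a linear form $k_e$ on $K_\Gamma$. The rank $\rank P$ of a subset $P\subset E\sqcup X$ is the rank of its forms. We call $P$ \textbf{closed} if no $k_e$ with $e\notin P$ lies in their span.

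A basis $B\subset E\sqcup X$ is the complement of a spanning tree in the graph obtained by joining all legs at an extra vertex. Hence the forms $k_b$, $b\in B$, are coordinates on $K_\Gamma$ over $\Z$.

We regard a subset $H\subset E$ as a subgraph containing all the vertices. The flows supported on $H$ form a group $K_H$, whose rank is the number $L(H)$ of loops of $H$. Contracting $H$ gives a split exact sequence
\begin{equation}\label{eq:exact}
0\longrightarrow K_H\longrightarrow K_\Gamma\longrightarrow K_{\Gamma/H}\longrightarrow0 .
\end{equation}
The vertices of $\Gamma/H$ are the components $\gamma$ of $H$. Each component is a graph whose legs are the remaining half-lines and legs at its vertices.

\begin{defn}
A \textbf{region} of $\Gamma$ is a subset $H\subset E$ whose components are one-particle irreducible (1PI), that is, have no bridge. A single vertex counts as 1PI. The lines of $H$ are called \textbf{hard} and the others \textbf{soft}.
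\end{defn}

For $e\in H$, the form $k_e$ vanishes on $K_H$ exactly when $e$ is a bridge of $H$. Thus $H$ is a region if and only if $(E\setminus H)\sqcup X$ is closed.

\subsection{Ladders}
\begin{defn}\label{defn:ladder}
A \textbf{ladder} on $\Gamma$ is a total order on $E\sqcup\{*\}$. We number its positions $1,\dots,n$, where $n=|E|+1$. We write $r$ for the position of $*$, and we give this position to all the legs. Let $P_i\subset E\sqcup X$ be the set of lines and legs in positions at most $i$. A basis $B$ is \textbf{adapted} to the ladder if $|B\cap P_i|=\rank P_i$ for all $i$.
\end{defn}

Adapted bases exist by the greedy algorithm. In such a basis
\begin{equation}\label{eq:adapted}
k_e=\sum_{b\in B}c_{eb}\,k_b,\qquad c_{eb}\in\Z,
\end{equation}
where $c_{eb}=0$ whenever the position of $b$ is greater than that of $e$. The symbol $*$ will mark the scale of the masses and external momenta.

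\part{Analytic aspects}

We fix a dimension $d$ and put $\T=\R^d/\Z^d$. Momenta are normalised so that the Brillouin zone is $\R^d/a^{-1}\Z^d$. We write $k$ for a physical momentum and $q=ak\in\T$ for the same momentum in lattice units.

\section{Symbols and cut-off integrals}

\subsection{Symbols on the Brillouin zone}
\begin{defn}\label{defn:symbol}
A \textbf{lattice symbol of order} $\omega\in\Z$ is a smooth function $f(q,\mu)$ on $(\T\times\R)\setminus\{0\}$ such that $(t,\xi)\mapsto t^{-\omega}f(t\xi)$, for $\xi\in\R^{d+1}\setminus\{0\}$ and small $t>0$, extends smoothly to $t=0$. The associated \textbf{propagator} of mass $m\ge0$ is
\[
D(a;k)=a^{-\omega}f(ak,am).
\]
Its Taylor series in $a$ is denoted by $\widehat D=\sum_{j\ge0}a^jf^{(j)}(k,m)$, where $f^{(j)}$ is homogeneous of degree $\omega+j$.
\end{defn}

When $m=0$ the variable $\mu$ is omitted. All these functions are given the value $0$ at the origin, so that massless zero modes are left out. Only small values of $\mu$ play a role.

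\begin{ex}\label{ex:symbols}
Let $Q(q,\mu)$ be a smooth matrix which is invertible away from the origin. Suppose that $Q(t\xi)=t^pQ_0(\xi)+O(t^{p+1})$, with $Q_0(\xi)$ invertible for $\xi\ne0$. Then the entries of $Q^{-1}$ are lattice symbols of order $-p$. The series $\widehat D$ is the inverse of the Taylor series of $a^{-p}Q(ak,am)$, so it is the propagator of a local quadratic action.

This covers scalar fields, ghosts, gauge fields in covariant gauges and Wilson fermions. For staggered fermions one takes a cell of $2^d$ sites as the unit cell. All poles are then folded onto the origin, and the entries of all propagators are again lattice symbols.
\end{ex}

We fix a smooth function $\varrho_0:\T\to[0,1/8]$ which equals $|q|^2$ near the origin and is positive elsewhere, and put $\varrho(q,\mu)=(\varrho_0(q)+\mu^2)^{1/2}$. We also fix a smooth function $\psi\geq 0$ supported in $[1/2,1]$, such that $c(z)=\int_0^\infty s^{-z}\psi(s)\,ds/s$ satisfies $c(0)=1$. Then
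\begin{equation}\label{eq:scale}
\varrho^z=\frac1{c(z)}\int_0^\infty t^z\,\psi(\varrho/t)\,\frac{dt}t .
\end{equation}
For $\varrho\le1/2$ only $t\le1$ contributes. All complex variables below are taken in the strip $|\Im z|<1$, where $c(z)\neq0$.

\begin{lem}\label{lem:G}
For a lattice symbol $f$ of order $\omega$, the function
\[
G(t,\xi)=t^{-\omega}f(t\xi)\,\psi\big(\varrho(t\xi)/t\big)
\]
is smooth on $[0,1]\times\R^{d+1}$. It vanishes for small $|\xi|$, uniformly in $t$.
\end{lem}
\begin{proof}
For $t>0$ the last factor vanishes near the singularities of $f$. For bounded $\xi$ and small $t$ it equals $\psi(|\xi|)$, and Definition \ref{defn:symbol} applies. The second claim follows from $\varrho(t\xi)\le Ct|\xi|$.
\end{proof}

\subsection{Integrals over ladders}
Let $\varphi$ be smooth on $[0,1]$, with Taylor coefficients $\varphi_j$ at zero. Its \textbf{cut-off integral} is the meromorphic continuation
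\[
\fp\int_0^1u^s\varphi\,\frac{du}u=\sum_{j<K}\frac{\varphi_j}{s+j}+\int_0^1u^s\Big(\varphi-\sum_{j<K}\varphi_ju^j\Big)\frac{du}u\qquad(\Re s>-K).
\]
In several variables we apply this formula in each variable.

Let $1\le r\le n$, and let $s_1,\dots,s_n$ be real affine functions of $z$ with integer values at $z=0$. Assume that $s_l$ is non-constant for $l<r$, and that $s_l-s_i$ is non-constant for $r\le l<i$. Let $\Phi\in C^\infty([0,1]^n)$, and let $\Phi_{ij}$ be the coefficient of $u_i^j$ in its Taylor series at $u_i=0$. For $0<\epsilon<1$ and $i\ge r$, put
\begin{align*}
J(\epsilon,z)&=\fp\int_{u_r\cdots u_n=\epsilon}\ \prod_lu_l^{s_l}\,\Phi\ d^\times u,\\
J_{ij}(z)&=\fp\int_{[0,1]^{n-1}}\ \prod_{l<r}u_l^{s_l}\prod_{l\ge r,\ l\ne i}u_l^{s_l-s_i-j}\ \Phi_{ij}\ d^\times u .
\end{align*}
Here $d^\times u=\prod_{l\ne i}du_l/u_l$. In the first integral this measure does not depend on the choice of $i\ge r$. Both functions have linear poles.

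\begin{prop}\label{prop:ladder}
For each integer $M$ there is a product $\Pi$ of linear forms such that
\[
\Pi(z)\Big(J(\epsilon,z)-\sum_{i\ge r}\ \sum_{s_i(0)+j<M}\epsilon^{s_i+j}J_{ij}(z)\Big)
\]
is holomorphic and uniformly $O(\epsilon^{M-1/2})$ on the set where $|s_l(z)-s_l(0)|<1/8$ for all $l$.
\end{prop}
\begin{proof}
First perform the cut-off integrals in the variables $u_l$, $l<r$. After multiplication by a product of linear forms, they give a bounded holomorphic family of smooth functions of the other variables. We may therefore assume that $r=1$.

Apply Taylor's formula in each $u_l$, keeping the powers $u_l^{j_l}$ with $s_l(0)+j_l<M$. This writes $\Phi\prod_l u_l^{s_l}$ as a finite sum of terms
\[
\prod_{l\in Y}u_l^{\sigma_l}\cdot\Psi\big((u_l)_{l\notin Y}\big),\qquad Y\subset\{1,\dots,n\},\quad\sigma_l=s_l+j_l .
\]
Here $\Re\sigma_l\le M-7/8$, and $|\Psi|\le Cv^{M-1/8}$ with $v=\prod_{l\notin Y}u_l$. The term with $Y=\emptyset$ contributes $O(\epsilon^{M-1/8}|\log\epsilon|^{n-1})$.

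For $Y\ne\emptyset$ and $0<x\le1$, induction on $|Y|$ gives
\[
\int_{\prod_{l\in Y} u_l=x}\ \prod_{l\in Y}u_l^{\sigma_l}\,d^\times u=\sum_{i\in Y}x^{\sigma_i}\prod_{l\in Y\setminus\{i\}}\frac1{\sigma_l-\sigma_i}.
\]
We use this with $x=\epsilon/v$. It remains to integrate $(\epsilon/v)^{\sigma_i}\Psi$ over the set $v\ge\epsilon$. On the complementary set the integrand is bounded by
\[
C(\epsilon/v)^{M-1/2}v^{M-1/8}=C\epsilon^{M-1/2}v^{3/8},
\]
and $v^{3/8}$ is integrable for the measure $\prod_{l\notin Y}du_l/u_l$. We may thus integrate over the whole cube, at the cost of $O(\epsilon^{M-1/2})$ times the above denominators.

For fixed $i$ and $j_i=j$, the sum of the resulting coefficients of $\epsilon^{s_i+j}$ is the defining formula of the cut-off integral $J_{ij}$. Each denominator is either a linear form or bounded away from zero, so we take for $\Pi$ a product of the former.
\end{proof}

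\section{Multivariate amplitudes}

\subsection{Lattice, hard and continuum amplitudes}
We decorate each line $e$ of $\Gamma$ with a lattice symbol $f_e$ of order $\omega_e$ and a mass $m_e$. We decorate each vertex $v$ with a smooth function $W_v$ of $a\in\R$ and of the momenta in $\T$ which enter $v$. Put $W=\prod_vW_v$ and $\omega_H=\sum_{e\in H}\omega_e$. The measure $dk$ on $K_\Gamma\otimes\R^d$ is one of the following.
\begin{itemize}
\item In \textbf{infinite volume}, it is the Lebesgue measure $\prod_{b\in B}d^dk_b$ for any basis $B$.
\item In a \textbf{box} of side $\ell$, it is $\ell^{-d\rank K_\Gamma}$ times the counting measure on a fixed coset of $K_\Gamma\otimes\ell^{-1}\Z^d$. The coset encodes the twists of the boundary conditions. In this case $a$ tends to zero with $\ell/a\in\Z$.
\end{itemize}
Let $\phi$ be a smooth compactly supported function of the external momenta $k_X$. For small $a$ we regard it as a function on the Brillouin zone. In a box, $\phi$ can select a single value of $k_X$.

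\begin{defn}
The \textbf{regularised lattice amplitude} is
\[
A_\Gamma(a,z)=\int_{K_\Gamma\otimes(\R^d/a^{-1}\Z^d)}\phi(k_X)\,W(ak,a)\prod_{e\in E}a^{-\omega_e-z_e}(f_e\varrho^{z_e})(ak_e,am_e)\,dk .
\]
\end{defn}
It converges when all $\Re z_e$ are large. At $z=0$ its integrand is that of the usual Feynman rules.

\begin{defn}\label{defn:hard}
Let $\gamma$ be a 1PI graph with set of lines $H$, and let $p$ be a real flow on $\gamma$ with values in $\R^d$. The \textbf{hard amplitude} is the formal series
\[
U_\gamma=a^{-dL(H)-\omega_H-z_H}\ \mathrm T_a\!\int_{K_H\otimes\T}W(q+ap,a)\prod_{e\in H}(f_e\varrho^{z_e})(q_e+ap_e,am_e)\,dq ,
\]
where $\mathrm T_a$ denotes the Taylor series at $a=0$.
\end{defn}
The coefficient of order $j$ of the Taylor series is defined when the $\Re z_e$ are so large that the $f_e\varrho^{z_e}$ are of class $C^j$. It is a polynomial of degree at most $j$ in $p$. By translation invariance of $dq$, it depends only on the values of $p$ on the legs. It does not involve the volume.

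Choose $\kappa>0$ smaller than every non-zero mass and, in a box, smaller than the norm of every non-zero momentum that a line can carry. Split $|\xi|^z=w_z^<(\xi)+w_z^>(\xi)$, where
\[
w_z^<(\xi)=\frac1{c(z)}\int_0^\kappa\tau^z\psi(|\xi|/\tau)\frac{d\tau}\tau,\qquad
w_z^>(\xi)=\frac1{c(z)}\int_\kappa^\infty\tau^z\psi(|\xi|/\tau)\frac{d\tau}\tau .
\]

\begin{defn}\label{defn:soft}
Let $\Gamma'$ be a graph with set of lines $S$. Decorate its vertices with polynomials $V_v$ in the entering momenta, and its lines with homogeneous functions $g_e$ of $\xi_e=(k_e,m_e)$, of integer degree and smooth away from zero. For $I\subset S$ put
\[
C_{\Gamma',I}(z)=\int_{K_{\Gamma'}\otimes\R^d}\phi(k_X)\prod_vV_v\prod_{e\in I}(g_ew^<_{z_e})(\xi_e)\prod_{e\in S\setminus I}(g_ew^>_{z_e})(\xi_e)\,dk .
\]
This converges when $\Re z_e\gg0$ for $e\in I$ and $\Re z_e\ll0$ for $e\notin I$. The \textbf{continuum amplitude} $C_{\Gamma'}[g;V]$ is the sum over $I$ of the meromorphic continuations, which exist by Theorem \ref{thm:regions}. We extend it multilinearly to formal series in $a$.
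\end{defn}

\begin{rk}
In a box, or if all lines are massive, only $I=\emptyset$ contributes. Then $C_{\Gamma'}$ is the continuation of the continuum amplitude with the regulators $|\xi_e|^{z_e}$. In general, a change of $\kappa$ or $\psi$ moves a smooth function, compactly supported away from zero, from $w^<$ to $w^>$. A line carrying such a function imposes no condition on its variable, so $C_{\Gamma'}$ does not change.
\end{rk}

\subsection{Flattening}
Let $a$ be small, so that $\varrho(ak_e,am_e)\le1/2$. Inserting \eqref{eq:scale} for each line gives
\begin{equation}\label{eq:AF}
A_\Gamma(a,z)=\frac1{\mathbf c(z)}\int_{[0,1]^E}\ \prod_{e\in E}\Big(\frac{t_e}a\Big)^{z_e}F(a,t)\prod_{e\in E}\frac{dt_e}{t_e},
\end{equation}
where $\mathbf c(z)=\prod_ec(z_e)$ and
\[
F(a,t)=\int\phi(k_X)\,W(ak,a)\prod_{e\in E}D_e(a;k_e)\,\psi\big(\varrho(ak_e,am_e)/t_e\big)\,dk .
\]
Put $t_*=\kappa a$, and $t_x=t_*$ for each leg $x$. Ordering the scales cuts the domain of \eqref{eq:AF} into sectors, one for each ladder. In a sector we write the scales as $t_1\le\dots\le t_n\le t_{n+1}=1$ and use the coordinates $u_i=t_i/t_{i+1}$. Thus $t_i=u_i\cdots u_n$ and $u_r\cdots u_n=\kappa a$.

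\begin{prop}\label{prop:flat}
For each ladder, with adapted basis $B$, there is a function $\Phi\in C^\infty([0,1]^n)$ such that, for small $a$, we have on the sector
\begin{equation}\label{eq:FPhi}
F(a,t)=\prod_{e\in E}\Big(\frac{t_e}a\Big)^{\omega_e}\prod_{b\in B}\Big(\frac{t_b}a\Big)^d\ \Phi(u).
\end{equation}
If $i\ge r$ and $P_i$ is not closed, then $\Phi$ vanishes near $u_i=0$.
\end{prop}
\begin{proof}
The factor $\psi(\varrho/t_e)$ vanishes unless $0<\varrho<t_e$. For a massive line, and for any line in a box, this forces $t_e>t_*$. If such a line precedes $*$, we take $\Phi=0$. From now on we assume that none does. In particular $r=1$ in a box.

Choose $\chi\in C_c^\infty(\R^d)$ whose integer translates have sum $1$ and whose support contains no non-zero integer point. Use the coordinates $q_b=ak_b$, $b\in B$, and unfold the torus by inserting $\prod_b\chi(q_b)$. Then substitute $q_b=t_by_b$.

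On the support of $\chi$ we have $|q|\le C\varrho(q,\mu)$. Hence $y_b$ is bounded when $b$ is a line. When $b$ is a leg it is bounded because of $\phi$. The bounds are uniform in $u$.

By \eqref{eq:adapted}, the line $e$ contributes $(t_e/a)^{\omega_e}G_e(t_e,\eta_e)$, where $G_e$ is the function of Lemma \ref{lem:G} and
\[
\eta_e=\Big(\sum_bc_{eb}\frac{t_b}{t_e}\,y_b,\ \frac{t_*}{t_e}\,\frac{m_e}\kappa\Big).
\]
In each ratio which actually occurs, the numerator does not come after the denominator. So $\eta_e$ is a polynomial in $(u,y)$. The same is true of $a$, of every $q_e$, and of the external momenta $k_x=\kappa\sum_bc_{xb}(t_b/t_*)y_b$. For small $a$ the $q_x$ are close to zero, so the periodicity of $\phi$ plays no role.

After we remove the powers displayed in \eqref{eq:FPhi}, the integrand is therefore a smooth function $\Psi(u,y)$ on $[0,1]^n\times(\R^d)^B$ with compact support. In infinite volume we take $\Phi=\int\Psi\,dy$.

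In a box we obtain a Riemann sum instead. The variable $y_b$ runs over $h_b(\theta_b+\Z^d)$ with weight $h_b^d$, where $\theta_b$ is fixed and $h_b=t_*/(\kappa\ell t_b)$ is a constant times a monomial in $u$. By Poisson summation,
\[
\Phi(u)=\sum_{\nu\in(\Z^d)^B}e^{2\pi i\langle\nu,\theta\rangle}\,\widehat\Psi\big(u,(\nu_b/h_b)_{b\in B}\big),
\]
where $\widehat\Psi$ is the Fourier transform in $y$. Each term, with all its derivatives in $u$ and $h$, is $O\big(\prod_{\nu_b\ne0}(h_b/|\nu_b|)^M\big)$ for every $M$. Hence the sum is smooth up to the faces $h_b=0$, and $\Phi$ is smooth on the closed cube.

Finally, suppose that $i\ge r$ and that $k_e$ lies in the span of $P_i$ for some line $e\notin P_i$. Then $\eta_e$ is divisible by $u_i$. By Lemma \ref{lem:G}, $\Psi$ vanishes for small $u_i$.
\end{proof}

Consequently, with the notation of Proposition \ref{prop:ladder},
\begin{equation}\label{eq:flat}
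A_\Gamma(a,z)=\frac{a^{-s_n}}{\mathbf c(z)}\sum_{\text{ladders}}J(\kappa a,z),\qquad s_i=\sum_{e\in P_i\cap E}(z_e+\omega_e)+d\rank P_i .
\end{equation}
The hypotheses of that proposition hold because distinct lines have distinct variables. The exponent $s_n$ is the same for all ladders.

\begin{coro}\label{coro:value}
The function $A_\Gamma(a,\cdot)$ is meromorphic with linear poles. If the lattice integral converges absolutely at $z=0$, then $A_\Gamma(a,\cdot)$ is holomorphic at zero and its value there is this integral. This is always the case in a box, and when all lines are massive.
\end{coro}
\begin{proof}
The continuation is given by \eqref{eq:flat}. Near zero its poles lie on hyperplanes $z_I=0$. Under the convergence hypothesis, the integral is holomorphic and bounded on the part of a neighbourhood of zero where all $\Re z_e>0$. The boundary of this set contains all small purely imaginary points of the hyperplane $z_I=0$. These points form a set of uniqueness in the hyperplane, so there is no pole along it. The value at zero follows by dominated convergence.
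\end{proof}

\subsection{Expansion by regions}
\begin{thm}\label{thm:regions}
\begin{enumerate}
\item The functions $C_{\Gamma',I}$ and the coefficients of $U_\gamma$ extend meromorphically, with linear poles.
\item Near zero, each coefficient of $a^{z_H}U_\gamma$ is a sum of holomorphic germs divided by at most $L(\gamma)$ linear forms.
\item In the sense of Definition \ref{defn:sim}, with terms ordered by the integer power of $a$,
\begin{equation}\label{eq:regions}
A_\Gamma(a,z)\ \sim\sum_{H\ \mathrm{region}}C_{\Gamma/H}\big[(\widehat D_e)_{e\notin H}\,;\,(U_\gamma)_{\gamma\subset H}\big],
\end{equation}
where $\gamma$ runs over the components of $H$.
\end{enumerate}
\end{thm}
\begin{proof}
We proceed in four steps.

\smallskip\noindent\textbf{(I) Expansion of each ladder.}
By \eqref{eq:flat} and Proposition \ref{prop:ladder}, $A_\Gamma$ is asymptotic to the sum of the terms
\begin{equation}\label{eq:term}
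\mathbf c(z)^{-1}a^{-s_n}(\kappa a)^{s_i+j}J_{ij}(z)
\end{equation}
over all ladders, all $i\ge r$ and all $j\ge0$. Let $H$ be the set of lines after position $i$, let $S=E\setminus H$, and let $I\subset S$ be the set of lines before $*$. By Proposition \ref{prop:flat}, the term vanishes unless $H$ is a region. By \eqref{eq:exact}, it depends on $a$ through the factor $a^{j-dL(H)-\omega_H-z_H}$.

\smallskip\noindent\textbf{(II) The Taylor coefficients.}
Fix $\tau_e>0$ for $e\in S$ and $t_e\in(0,1)$ for $e\in H$. Put $t_e=a\tau_e$ for $e\in S$, and let $a$ tend to zero. Choose a splitting of \eqref{eq:exact} and write $k=k'+q/a$, where $k'$ comes from $\Gamma/H$ and $q\in K_H\otimes\T$.

The function $\phi$ and the cut-offs on the soft lines confine $k'$ to a bounded set independent of $a$. On this set $\varrho(ak_e,am_e)=a|\xi_e|$ for $e\in S$ and small $a$. Therefore
\begin{multline}\label{eq:split}
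a^{dL(H)+\omega_H}F(a,t)=\int dk'\,\phi(k'_X)\prod_{e\in S}D_e(a;k'_e)\,\psi(|\xi_e|/\tau_e)\\
\times\int_{K_H\otimes\T}dq\ W(q+ak',a)\prod_{e\in H}\big(f_e\,\psi(\varrho/t_e)\big)(q_e+ak'_e,am_e)\ +\ O(a^\infty).
\end{multline}
The error occurs only in a box. There the inner integral replaces a Riemann sum, of mesh $a/\ell$, of a smooth function on a torus.

The integrand of \eqref{eq:split} is smooth in $a$ at $a=0$. So the right-hand side has an expansion $\sum_ja^jF_j(\tau,t)$, obtained by Taylor expansion under the integral signs.

Now suppose that the $\tau_e$ and $\kappa$, and also the hard scales $t_e$, are ordered as in our ladder. As $a\to0$, the $u_l$ with $l\ne i$ stay fixed, while $u_i$ is proportional to $a$. By uniqueness of asymptotic expansions, $a^{j-dL(H)-\omega_H}F_j$ is the right-hand side of \eqref{eq:FPhi} with $\Phi$ replaced by $u_i^j\Phi_{ij}$.

\smallskip\noindent\textbf{(III) Integration over the scales.}
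Fix $I$, $H$ and $j$, and consider the domain
\[
\Re z_e\gg0\quad(e\in I\cup H),\qquad\Re z_e\ll0\quad(e\in S\setminus I).
\]
There all the exponents in $J_{ij}$ have positive real part, so $J_{ij}$ is an ordinary integral. The variables $u_l$, $l\neq i$, are the successive ratios of the $\tau_e$ and $\kappa$, and those of the hard scales and $1$. By (II), the sum of the terms \eqref{eq:term} with the given $I$, $H$ and $j$ is
\begin{equation}\label{eq:scales}
\frac{a^{j-dL(H)-\omega_H-z_H}}{\mathbf c(z)}\int F_j(\tau,t)\prod_{e\in S}\tau_e^{z_e}\frac{d\tau_e}{\tau_e}\prod_{e\in H}t_e^{z_e}\frac{dt_e}{t_e}.
\end{equation}
The integral runs over $\tau_e<\kappa$ for $e\in I$, over $\tau_e>\kappa$ for $e\in S\setminus I$, and over $t_e<1$ for $e\in H$.

The integrand which defines $F_j$ is bounded by a finite sum of monomials in the scales and their inverses. It is supported where $|k'|\le C(1+\sum_e\tau_e)$. After shrinking the domain of $z$ we may therefore integrate over the scales first.

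The soft scales produce $w_{z_e}^<$ for $e\in I$ and $w_{z_e}^>$ for $e\in S\setminus I$. By \eqref{eq:scale}, the hard scales restore $\varrho^{z_e}$, and this commutes with the derivatives in $a$. The integral over $K_H\otimes\T$ is a product over the components of $H$. Thus \eqref{eq:scales} is the term of order $j$ in $C_{\Gamma/H,I}[\widehat D;U]$, counted from the leading power $a^{-dL(H)-\omega_H-z_H}$.

\smallskip\noindent\textbf{(IV) Continuation.}
The terms \eqref{eq:term} are meromorphic with linear poles, so the same holds for \eqref{eq:scales}. Two special cases give (1).

First take $\Gamma=\Gamma'$ and $H=\emptyset$. By multilinearity we may assume that the $V_v$ are homogeneous. Choose the $f_e$ and the $W_v$ equal to $g_e$ and $V_v$ near the origin. The only non-zero term \eqref{eq:scales} with given $I$ is then a power of $a$ times $C_{\Gamma',I}$.

Next take $\Gamma=\gamma$ in infinite volume, with all lines hard. Then \eqref{eq:scales} is a term of $U_\gamma$ integrated against $\phi$. Finitely many choices of $\phi$ recover all the coefficients of this polynomial.

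In the second case $r=i=1$, and $P_1=X$ is closed. By Proposition \ref{prop:flat}, the cut-off integral in $u_l$, $l\ge2$, has a pole only if $P_l$ is closed. It then contributes at most one linear form to the denominator near zero. The closed sets in a chain have distinct ranks, so there are at most $L(\gamma)$ such indices $l$. This proves (2).

The identity found in (III) now holds near zero by analytic continuation. Summing it over $I$, $H$ and $j$ proves (3).
\end{proof}

\part{Symanzik's expansion}

We now apply the evaluation map of Part 1 to the expansion of Part 2.

\section{The effective action}

\subsection{Expansion of a single amplitude}
We call $\calr A_\Gamma(a)$ the \textbf{lattice amplitude}. By Corollary \ref{coro:value}, it is the usual one whenever the latter converges absolutely. The only other case is an infrared divergent graph in infinite volume, to which $\calr$ assigns a finite value.

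We call $\calr C_{\Gamma'}$ the \textbf{renormalised continuum amplitude}. This is analytic renormalisation with multivariate minimal subtraction, in which infrared poles, if there are any, are also subtracted. It makes no reference to the lattice. Finally, $\calr U_\gamma$ is obtained by applying $\calr$ to each term of $U_\gamma$, including the factor $a^{-z_H}$.

\begin{thm}\label{thm:S1}
For every decorated graph $\Gamma$, in infinite volume or in a box,
\begin{equation}\label{eq:ren}
\calr A_\Gamma(a)\ \sim\sum_{H\ \mathrm{region}}(\calr C_{\Gamma/H})\big[(\widehat D_e)_{e\notin H}\,;\,(\calr U_\gamma)_{\gamma\subset H}\big]\qquad(a\to0).
\end{equation}
Each $\calr U_\gamma$ is a formal Laurent series in $a$. Its coefficients are polynomials in the momenta and in $\log a$, of degree at most $L(\gamma)$ in $\log a$. In particular \textup{(S1)} holds.
\end{thm}
\begin{proof}
By Corollary \ref{coro:termwise}(1), we may apply $\calr$ to \eqref{eq:regions} term by term. Expand the $U_\gamma$ in monomials in the momenta. Each term becomes a finite sum of products
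\[
C(z)\prod_\gamma a^{-z_\gamma}h_\gamma(z),
\]
multiplied by an integer power of $a$, where $z_\gamma$ is the sum of the variables of the lines of $\gamma$. The continuum amplitude $C$ depends only on the variables of the soft lines. The factor $a^{-z_\gamma}h_\gamma$ depends only on those of the lines of $\gamma$. These sets of variables are disjoint, so \eqref{eq:loc} gives \eqref{eq:ren}.

The bound on the degree follows from Theorem \ref{thm:regions}(2) and Corollary \ref{coro:termwise}(2). Since $\sum_\gamma L(\gamma)=L(H)\le L(\Gamma)$, we obtain (S1).
\end{proof}

\begin{ex}
For one vertex with one massless self-loop in $d=2$, Theorem \ref{thm:regions} gives \eqref{eq:tadpole}. With $L$ self-loops the amplitude is the $L$-th power of this one. It is therefore asymptotic to $(\frac1{2\pi}\log N)^L$, and the bound in (S1) is sharp.
\end{ex}

\subsection{Summation over graphs}
\begin{defn}
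A \textbf{lattice model} consists of finitely many field components, even or odd, together with propagators and vertices.
\begin{itemize}
\item Each entry of the propagator matrix is as in Definition \ref{defn:symbol}.
\item Each vertex is a finite sum of functions $a^pW_v(ak,a)$, with $p\in\Z$ and $W_v$ smooth, multiplied by a positive power of a formal coupling $g$. There are finitely many vertices of each order in $g$.
\end{itemize}
In a box, each component may carry a twist, provided that the propagators and vertices conserve twists. The \textbf{connected amputated functions} of the model are the formal series $\sum_\Gamma\calr A_\Gamma/|\Aut\Gamma|$ in $g$. The sum runs over connected graphs with given labelled legs, and includes the sums over components and the usual signs.
\end{defn}

The perturbation series of gauge-fixed lattice gauge theory has this form, with the propagators of Example \ref{ex:symbols}. The measure and ghost terms supply some of its vertices. Sources for local composite fields can be included as additional legs.

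\begin{defn}
The \textbf{effective vertex} with a given set of labelled legs is
\begin{equation}\label{eq:Veff}
V^{\eff}=\sum_{\gamma\ \mathrm{1PI}}\frac{\calr U_\gamma}{|\Aut\gamma|},
\end{equation}
where the sum runs over the 1PI graphs of the model with these legs, single vertices included. The \textbf{effective theory} is the continuum theory with propagators $\widehat D$ and vertices $V^{\eff}$, renormalised by $\calr$.
\end{defn}

\begin{thm}\label{thm:S2}
Consider any lattice model.
\begin{enumerate}
\item At each order in $g$, the effective vertices are formal Laurent series in $a$ whose coefficients are polynomials in the momenta and in $\log a$. They do not depend on the volume or on the twists.
\item At each order in $g$, in infinite volume and in every box, the connected amputated functions of the model are asymptotic as $a\to0$, to all orders in $a$, to those of the effective theory.
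\end{enumerate}
In other words, \textup{(S2)} holds.
\end{thm}
\begin{proof}
At each order in $g$ only finitely many graphs occur. So (1) follows from Theorem \ref{thm:S1} and Definition \ref{defn:hard}.

For (2), sum \eqref{eq:ren} over $\Gamma$. The right-hand side becomes a sum over pairs $(\Gamma,H)$. By the orbit--stabiliser formula, each isomorphism class of pairs has the inverse of the order of its automorphism group as weight.

Such a pair is the same thing as a connected graph $\Gamma'=\Gamma/H$ together with a 1PI graph $\gamma_v$ at each vertex $v$, whose legs are identified with the half-lines and legs at $v$. This correspondence respects isomorphisms. For fixed $\Gamma'$, the group $\Aut\Gamma'$ permutes the families $(\gamma_v)$ of isomorphism classes of graphs with labelled legs. The automorphism group of the pair is an extension of the stabiliser of the family by $\prod_v\Aut\gamma_v$. The signs for odd fields agree, since they do not depend on whether the hard lines are contracted first. The sum is therefore
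\[
\sum_{\Gamma'}\frac1{|\Aut\Gamma'|}\sum_{(\gamma_v)}(\calr C_{\Gamma'})\Big[\widehat D\,;\Big(\frac{\calr U_{\gamma_v}}{|\Aut\gamma_v|}\Big)_v\Big]
=\sum_{\Gamma'}\frac{(\calr C_{\Gamma'})[\widehat D\,;V^{\eff}]}{|\Aut\Gamma'|},
\]
by multilinearity. This is the perturbation series of the effective theory.
\end{proof}

\subsection{Improvement to all orders}
By multilinearity, Theorem \ref{thm:S2} remains true for lattice vertices with coefficients in $\C[\log a]$.

\begin{coro}\label{coro:improve}
Let $M\ge1$, and consider a lattice model whose propagators satisfy $\widehat D=f^{(0)}+O(a^M)$. Let $V$ be any family of polynomial continuum vertices, independent of $a$, with finitely many of each positive order in $g$. One can add finitely many vertices of each order to the model, independent of the volume, so that the following hold.
\begin{enumerate}
\item The added vertices are trigonometric polynomials in the lattice momenta, with coefficients in $\C[a^{\pm1},\log a]$.
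\item At each order in $g$, the connected amputated functions of the new model differ from the renormalised ones of the continuum theory $(f^{(0)},V)$ by $O(a^M|\log a|^\nu)$, for some $\nu$.
\end{enumerate}
\end{coro}
\begin{proof}
We arrange that $V^{\eff}-V$ contains only powers $a^j$ with $j\ge M$. We argue by induction on the order $w$ in $g$ and, for fixed $w$, by descending induction on the number $s$ of legs.

Add a vertex of order $w$ with $s$ legs. By \eqref{eq:Veff}, this changes the effective vertex of order $w$ with $s$ legs by the Taylor series of the new vertex. Its other effects occur at higher order, or at order $w$ with fewer legs.

The terms to be cancelled form a finite sum of monomials $a^j(\log a)^\nu p^\alpha$. Every polynomial in $q=ap$ is, to any prescribed order, the Taylor series of a trigonometric polynomial. After symmetrising in the legs, we can therefore cancel these terms by a vertex of the stated form.

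The map $\calr C_{\Gamma'}$ is multilinear and does not depend on $a$. Hence the effective theory differs from $(f^{(0)},V)$ only by terms with $j\geq M$, and Theorem \ref{thm:S2} concludes the proof.
\end{proof}

\begin{rk}
For $M=1$ the hypothesis is automatic. The corollary then says that all discretisations with the same leading propagators have the same continuum limits, after local counterterms are added. In a gauge theory the regulators $\varrho^{z_e}$ break gauge invariance, and we do not claim that these counterterms or the vertices \eqref{eq:Veff} are gauge invariant.
\end{rk}

\end{document}
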